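# Generic scarring on closed geodesics of surfaces

Claude

*Autonomous unpublished manuscript*

**Abstract.** A closed geodesic is a *full scar* if some sequence of Laplace eigenfunctions concentrates all its mass on it. For unstable geodesics, the known examples come from integrable systems. We prove that for a $C^2$-generic metric on a closed orientable surface, either the geodesic flow is Anosov or every closed geodesic is a full scar. On the sphere and the torus, only the second case occurs. In the $C^\infty$ topology, we prove that a generic metric with an elliptic closed geodesic has a horseshoe all of whose closed orbits are full scars. The proof combines a spectral averaging argument of Hassell and Colin de Verdière with an approximation of hyperbolic closed geodesics by elliptic ones. The approximation comes from the band spectrum of Hill's equation in class $C^2$, and from homoclinic tangencies in class $C^\infty$.

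## 1. Introduction

### 1.1. Quantum limits and full scars

High-frequency eigenfunctions of the Laplacian define measures that are invariant under the geodesic flow. Deciding which invariant measures arise in this way is a basic open problem of spectral geometry [Ze]. The simplest candidates are the measures carried by closed geodesics.

Throughout, $M$ is a closed connected orientable surface and $S=(T^*M\setminus 0)/\mathbb R_+$. A metric $g$ identifies $S$ with its unit cotangent bundle, so its geodesic flow acts on $S$. For a measure $\nu$ on $S$, let $\nu^{\rm sym}$ be the average of $\nu$ and its image under the flip $(x,\xi)\mapsto(x,-\xi)$. For a closed geodesic $\gamma$, we set $\mu_\gamma=\delta_\gamma^{\rm sym}$, where $\delta_\gamma$ is the invariant probability on the corresponding periodic orbit.

**Definition.** A probability $\mu$ on $S$ is a **quantum limit** of $g$ if there are real $L^2$-normalized eigenfunctions $\psi_j$ of $\Delta_g$, with eigenvalues tending to infinity, such that
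$$\langle A\psi_j,\psi_j\rangle_g\longrightarrow\int_S\sigma_A\,d\mu$$
for every classical pseudodifferential operator $A$ of order $0$, with principal symbol $\sigma_A$. A closed geodesic $\gamma$ is a **full scar** if $\mu_\gamma$ is a quantum limit.

For a full scar, the measures $\psi_j^2\,d{\rm vol}_g$ converge to normalized arc length on $\gamma$. The following is known.

- On the round sphere, every great circle is a full scar (see [JZ] for more).
- For a smooth metric with Anosov geodesic flow, there is no full scar, by Anantharaman's entropy bound [An].
- A non-resonant elliptic closed geodesic carries quasimodes [BL, Ra]. Quasimodes need not be close to eigenfunctions [Ar]. However, Colin de Verdière [CdV], adapting an argument of Hassell [Ha], obtained eigenfunctions located on such a geodesic for almost every metric in suitable families.
- A hyperbolic closed geodesic can carry quasimodes of logarithmic accuracy [Br, EN]. Colin de Verdière and Parisse [CdVP] found true eigenfunctions concentrating on a hyperbolic parallel of a surface of revolution.

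As far as we know, the published examples of hyperbolic full scars all rest on separation of variables or quantum integrability, which a generic perturbation destroys. This leaves the following problem.

**Problem.** Which closed geodesics of a generic metric are full scars? Can a hyperbolic one be a full scar?

Let $\mathcal G^r$ be the space of $C^r$ metrics on $M$ with the $C^r$ topology. A property is *generic* if it holds on a countable intersection of dense open sets. Our first result solves the problem for non-Anosov metrics in class $C^2$.

**Theorem A.** *For a generic $g\in\mathcal G^2$, either the geodesic flow of $g$ is Anosov, or every closed geodesic of $g$ is a full scar.*

The sphere and the torus carry no Anosov metric [Kl]. The set of quantum limits is closed, and periodic measures are dense among the invariant probabilities of a horseshoe [Si]. Hence:

**Corollary.** *For a generic $g\in\mathcal G^2$:*

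1. *If $M$ is the sphere or the torus, every closed geodesic is a full scar.*
2. *If $g$ is not Anosov, $\nu^{\rm sym}$ is a quantum limit for every invariant probability $\nu$ carried by a horseshoe.*
3. *If the Liouville measure is the only quantum limit, then $g$ is Anosov.*

Item 3 is a generic converse to quantum unique ergodicity. Compare Nonnenmacher's question on how much hyperbolicity this property requires [No].

The closest dynamical result is due to Contreras and Mazzucchelli [CM]: a $C^2$-generic metric is Anosov or has an elliptic closed geodesic. It is the Riemannian counterpart of a theorem of Newhouse [Ne]. For Theorem A, we need elliptic geodesics that approximate, as measures, each prescribed hyperbolic one.

### 1.2. Smooth metrics

Hyperbolic full scars also occur generically for smooth metrics. Let $\mathcal E\subset\mathcal G^\infty$ be the set of smooth metrics having an elliptic closed geodesic. It is open, and it is non-empty on every surface.

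**Theorem B.** *The geodesic flow of a generic $g\in\mathcal E$ has a horseshoe $\Lambda$ such that $\nu^{\rm sym}$ is a quantum limit for every invariant probability $\nu$ on $\Lambda$. In particular, infinitely many hyperbolic closed geodesics of $g$ are full scars.*

In both theorems, the concentrating eigenfunctions can be extracted from any real orthonormal eigenbasis. The proofs give no bound on how sparse these subsequences are. They also leave two points open.

**Question.** Does Theorem A hold in $\mathcal G^\infty$? Do hyperbolic full scars occur for a set of parameters of positive measure in typical families of metrics?

## Notations

The Laplacian is non-negative, and closed geodesics are prime. Transversally to the flow, the linearized dynamics along a unit speed geodesic is given by the Jacobi equation
$$J''+KJ=0,\tag{1}$$
where $K$ is the curvature along the geodesic. Transfer matrices act on $(J,J')$ and lie in ${\rm SL}_2(\mathbb R)$. A closed geodesic is *elliptic* if the trace of its monodromy lies in $(-2,2)$, and *hyperbolic* if it lies outside $[-2,2]$.

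Along an orbit homoclinic to a hyperbolic closed geodesic, (1) has non-zero solutions $J^u$ and $J^s$ decaying at $-\infty$ and $+\infty$ respectively. The orbit is a *homoclinic tangency* if they are proportional, and is transverse otherwise.

A metric is *Kupka–Smale* if no multiplier of a closed geodesic is a root of unity, and all homoclinic and heteroclinic orbits of hyperbolic closed geodesics are transverse. This property is generic in $\mathcal G^r$ for $2\le r\le\infty$ [Ano, CP]. The facts from hyperbolic dynamics that we use are listed at the end of the Appendix.

## 2. Example

Take a closed surface of curvature $-1$, a closed geodesic $\gamma$ on it, and a small disc disjoint from $\gamma$. Inside the disc, replace the metric by a bulb containing a zone $dx^2+\rho(x)^2d\theta^2$, where $\rho$ has a non-degenerate maximum at $x=0$. The parallel $x=0$ is a closed geodesic. Its monodromy has trace
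$$2\cos\Big(2\pi\sqrt{-\rho(0)\rho''(0)}\Big),$$
so we can choose $\rho$ to make it elliptic. Call the resulting metric $g_0$.

Every metric $C^2$-close to $g_0$ has an elliptic closed geodesic, and so is not Anosov. Theorem A gives:

**Proposition.** *For a generic metric $C^2$-close to $g_0$, the continuation of $\gamma$ is a full scar.*

This geodesic never enters the disc, and outside the disc the curvature is close to $-1$.

## 3. Elliptic Limits and Strategy

### 3.1. Elliptic limits

From now on, $r\in\{2,\infty\}$. The space ${\rm Prob}(S)$ carries the weak-$*$ topology.

**Definition.** Let $\mathcal Z^r$ be the closure in $\mathcal G^r\times{\rm Prob}(S)$ of the set of pairs $(g,\mu_\gamma)$, where $g$ is smooth and $\gamma$ is an elliptic closed geodesic of $g$. If $(g,\mu)\in\mathcal Z^r$, we call $\mu$ a **$C^r$-elliptic limit** at $g$.

All the spectral theory in the paper goes into the following statement.

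**Theorem C.** *For a generic $g\in\mathcal G^r$, every $C^r$-elliptic limit at $g$ is a quantum limit of $g$.*

We create elliptic geodesics with a classical type of perturbation (compare [KT, CP]). Let $g$ be smooth, and let $(x,y)$ be Fermi coordinates along a simple geodesic arc $\{0\le x\le\ell,\ y=0\}$. Fix $\chi\in C_c^\infty(-1,1)$ equal to $1$ near $0$. For $b\in C_c^\infty(0,\ell)$ and small $\eta>0$, set
$$\varphi(x,y)=-\tfrac12\,b(x)\,y^2\chi(y/\eta).$$

**Lemma 3.1.** *The arc is a unit speed geodesic of $e^{2\varphi}g$, and the curvature along it is $K+b$. Moreover, $\|\varphi\|_{C^2}\le C\|b\|_\infty+o(1)$ as $\eta\to0$, with $C$ independent of the arc and of $b$.*

*Proof.* Both $\varphi$ and $d\varphi$ vanish on the arc, so it remains a unit speed geodesic. The new curvature is $e^{-2\varphi}(K+\Delta_g\varphi)$, which equals $K+b$ on the arc. Finally, $|\partial_y^2\varphi|\le C\|b\|_\infty$, and the other derivatives of order at most two are $O(\eta)$. ∎

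Let $B(s)$ be the transfer matrix across the arc for the curvature $K+sb$. Let $J_1,J_2$ solve (1), with $v_1=(J_1,J_1')(0)$ and $v_2=(J_2,J_2')(\ell)$. Let $J_{1,s}$ solve the perturbed equation with initial data $v_1$. Integrating the derivative of the Wronskian of $J_{1,s}$ and $J_2$ gives
$$\det\big(B(s)v_1,v_2\big)=\det\big(B(0)v_1,v_2\big)+s\int_0^\ell b\,J_{1,s}J_2\,dx.\tag{2}$$

### 3.2. Strategy and organization of the paper

In Section 4, we prove Theorem C. After a small perturbation, an elliptic geodesic almost carries a high-frequency eigenfunction. Suitably formulated, this is an open condition on the metric, so Baire's theorem applies.

It then remains to show that hyperbolic closed geodesics give elliptic limits. We use long closed geodesics which spend nearly all their time near the given one, and make them elliptic by changing the curvature along them.

In Section 5, we prove Theorem A. For a non-Anosov Kupka–Smale metric, every homoclinic class carries a bounded Jacobi field. This field is an approximate eigenfunction for the Hill operator of any closed geodesic passing nearby. A small shift of the curvature then moves that geodesic into a stability band.

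This shift is small only in the $C^2$ topology. In Section 6, we prove Theorem B with a perturbation supported in a fixed disc, which is possible near a homoclinic tangency. Two technical statements are proved in the Appendix.

## 4. From quasimodes to eigenfunctions: Proof of Theorem C

### 4.1. An open condition

Fix operators $A_k$ of order $0$ whose principal symbols $a_k$ span a dense subspace of $C^0(S)$. We normalize them to have norm at most $1$ on the $L^2$ space of a reference metric. Put
$$d(\mu,\nu)=\sum_{k\ge1}2^{-k}\Big|\int a_k\,d\mu-\int a_k\,d\nu\Big|,\qquad
D_g(u,\mu)=\sum_{k\ge1}2^{-k}\Big|\langle A_ku,u\rangle_g-\int a_k\,d\mu\Big|.$$
The distance $d$ induces the weak-$*$ topology.

Normalized eigenfunctions $\psi_j$ with eigenvalues tending to infinity converge weakly to $0$. Hence $\limsup\|A\psi_j\|\le C\sup|\sigma_A|$ for every $A$ of order $0$. It follows that $\mu$ is a quantum limit as soon as $D_g(\psi_j,\mu)\to0$.

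For an interval $I$, let $V_g(I)$ be the real span of the real eigenfunctions with eigenvalue in $I$. Let $\mathcal O(\mu,n)$ be the set of $g\in\mathcal G^r$ for which there is a compact interval $I\subset(n,\infty)$ such that:

- $V_g(I)\ne\{0\}$, and the endpoints of $I$ are not eigenvalues;
- $D_g(u,\mu)<1/n$ for every unit vector $u\in V_g(I)$.

The operator $(\Delta_g+1)^{-1}$ depends continuously on $g$ in operator norm. So does the finite rank spectral projector associated with $I$. Thus $\mathcal O(\mu,n)$ is open. The triangle inequality gives
$$d(\mu,\nu)<\tfrac1{2n}\quad\Longrightarrow\quad\mathcal O(\mu,2n)\subset\mathcal O(\nu,n).\tag{3}$$

**Proposition 4.1.** *Let $\gamma$ be an elliptic closed geodesic of a smooth metric $g$. For every $n$, the metric $g$ is a $C^\infty$ limit of smooth metrics in $\mathcal O(\mu_\gamma,n)$.*

*Proof of Theorem C.* Let $(\nu_i)$ be a dense sequence in ${\rm Prob}(S)$. The boundaries of the open sets $\mathcal O(\nu_i,n)$ are closed and nowhere dense, so a generic $g$ lies in none of them. Take such a $g$, and suppose that $(g,\mu)\in\mathcal Z^r$.

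By Proposition 4.1 and (3), $g$ lies in the closure of $\mathcal O(\mu,2n)$ for every $n$. Choose $i$ with $d(\mu,\nu_i)<1/(2n)$. By (3), $g$ lies in the closure of $\mathcal O(\nu_i,n)$, hence in this set itself.

Any real orthonormal eigenbasis therefore contains a function $\psi_n$ with eigenvalue larger than $n$ and $D_g(\psi_n,\mu)<2/n$. So $\mu$ is a quantum limit. ∎

### 4.2. Spectral averaging

Proposition 4.1 is a variant of the result of [CdV], and its proof follows the idea of [Ha, CdV]. We give it because we need to control a whole spectral subspace. We use the following construction, recalled in [CdV, Theorem 2.1].

**Theorem D** (Babich–Lazutkin [BL], Ralston [Ra]). *Let $\gamma$ be an elliptic closed geodesic of a smooth metric $g$, whose multipliers are not roots of unity. There are numbers $E_m\to\infty$ and $L^2$-normalized functions $u_m$ such that*
$$\|(\Delta_g-E_m)u_m\|=O(E_m^{-\infty}),\qquad \|u_m\|_{L^2(F)}=O(E_m^{-\infty})$$
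*for every compact set $F\subset M$ disjoint from $\gamma$.*

*Proof of Proposition 4.1.* An elliptic closed geodesic persists under perturbation. By (3) and the density of Kupka–Smale metrics, we may assume that Theorem D applies.

**Step 1: The family of metrics.** Let $N$ be the closed $\rho$-neighborhood of $\gamma$ in $M$. For small $\rho$, every probability on $S$ which is flow invariant, flip invariant and supported over $N$ lies within $1/(2n)$ of $\mu_\gamma$. Indeed, a limit of such measures as $\rho\to0$ is carried by geodesics contained in $\gamma$. These are the two orientations of $\gamma$, so the limit is $\mu_\gamma$.

Fix such a $\rho$ and a smooth function $f\ge0$ whose zero set is $N$. For $t\in[0,1]$, set $g_t=(1+tf)g$. Since $f$ and $df$ vanish on $N$, the geodesic vector fields of $g_t$ and $g$ agree over $N$.

In dimension two, $\Delta_{g_t}=(1+tf)^{-1}\Delta_g$. Hence, uniformly in $t$,
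$$(\Delta_{g_t}-E_m)u_m=(1+tf)^{-1}\big((\Delta_g-E_m)u_m-tE_mfu_m\big)=O(E_m^{-\infty}).$$
For large $m$ and every $t$, the operator $\Delta_{g_t}$ thus has an eigenvalue in the interior of
$$I_m=[E_m-E_m^{-1},\,E_m+E_m^{-1}].$$

**Step 2: Averaging in $t$.** By the Kato–Rellich theorem, there is an orthonormal eigenbasis $\psi_j(t)$ of $L^2(g_t)$, with eigenvalues $\lambda_j(t)$, depending analytically on $t$. Differentiating $\Delta_g\psi_j=\lambda_j(1+tf)\psi_j$ gives
$$\lambda_j'(t)=-\lambda_j(t)\int f\,|\psi_j(t)|^2\,d{\rm vol}_g\le0.$$
Put
$$F_m(t)=\sum_{\lambda_j(t)\in I_m}\int f\,|\psi_j(t)|^2\,d{\rm vol}_g=\sum_{\lambda_j(t)\in I_m}\frac{|\lambda_j'(t)|}{\lambda_j(t)}.$$
Each branch is monotone, so it contributes at most $\int_{I_m}d\lambda/\lambda=O(E_m^{-2})$ to $\int_0^1F_m\,dt$. A branch meeting $I_m$ satisfies $\lambda_j(1)\le E_m+1$, and by Weyl's law there are $O(E_m)$ such branches. Therefore
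$$\int_0^1F_m(t)\,dt=O(E_m^{-1}).$$
By Fatou's lemma, there are arbitrarily small $t>0$ for which $F_m(t)\to0$ along a subsequence. Fix such a $t$ and such a subsequence.

**Step 3: Conclusion.** Let $v_m\in V_{g_t}(I_m)$ be arbitrary unit vectors. A non-negative quadratic form is bounded on the unit sphere by its trace, so
$$\int f\,v_m^2\,d{\rm vol}_g\le F_m(t)\longrightarrow0.$$
We also have $\|(\Delta_{g_t}-E_m)v_m\|\le E_m^{-1}$.

Every microlocal defect measure of $(v_m)$ is therefore a probability supported over $N$ and invariant under the flow of $g_t$ [Zw, Chapter 5]. By Step 1, it is invariant under the flow of $g$. It is flip invariant because $v_m$ is real. So it lies within $1/(2n)$ of $\mu_\gamma$.

As the vectors $v_m$ were arbitrary, for large $m$ in the subsequence every unit vector $v\in V_{g_t}(I_m)$ satisfies $D_{g_t}(v,\mu_\gamma)<1/n$. Shrinking $I_m$ slightly so that its endpoints are not eigenvalues, we get $g_t\in\mathcal O(\mu_\gamma,n)$. ∎

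## 5. Hill's equation: Proof of Theorem A

**Proposition 5.1.** *Let $g$ be a smooth Kupka–Smale metric which is not Anosov. Then $(g,\mu_\gamma)\in\mathcal Z^2$ for every closed geodesic $\gamma$ of $g$.*

*Proof of Theorem A.* Anosov metrics form an open subset of $\mathcal G^2$, whose boundary is nowhere dense. A generic $g$ lies outside this boundary, has only non-degenerate closed geodesics, and satisfies Theorem C.

Suppose that such a $g$ is not Anosov, and let $\gamma$ be one of its closed geodesics. There are smooth Kupka–Smale metrics $g_j\to g$ in $\mathcal G^2$, none of them Anosov. The geodesic $\gamma$ has continuations $\gamma_j$, and $\mu_{\gamma_j}\to\mu_\gamma$. By Proposition 5.1, the pairs $(g_j,\mu_{\gamma_j})$ lie in the closed set $\mathcal Z^2$. Hence $(g,\mu_\gamma)\in\mathcal Z^2$, and $\gamma$ is a full scar by Theorem C. ∎

The global input for Proposition 5.1 is the following theorem.

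**Theorem E** (Contreras–Oliveira [CO, Theorem A]). *Let $\gamma$ be a hyperbolic closed geodesic of a smooth Kupka–Smale metric on a closed surface. Then every component of $W^u(\gamma)\setminus\gamma$ contains an orbit homoclinic to $\gamma$.*

In the Appendix, we deduce:

**Lemma 5.2.** *If a smooth Kupka–Smale metric has a uniformly hyperbolic homoclinic class, then it is Anosov.*

*Proof of Proposition 5.1.* If $\gamma$ is elliptic, there is nothing to prove. Otherwise it is hyperbolic. Let $H$ be its homoclinic class, and fix $\varepsilon>0$. We use the relation between non-hyperbolicity and spectrum found in Johnson's work on Schrödinger operators [Jo].

**Step 1: An approximate eigenfunction.** By Lemma 5.2, $H$ is not uniformly hyperbolic. Periodic orbits are dense in $H$, so Selgrade's criterion (see the Appendix) applies. It gives a point $z\in H$ and a non-zero solution $J$ of (1) along the orbit of $z$, with $J$ and $J'$ bounded.

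Set $u(x)=\chi(x/R)J(x)$. Then
$$u''+Ku=2R^{-1}\chi'(x/R)J'+R^{-2}\chi''(x/R)J.$$
The right-hand side has $L^2$ norm $O(R^{-1/2})$, while $\|u\|_{L^2}$ stays bounded below as $R\to\infty$. We fix $R$ so large that
$$\|u''+Ku\|_{L^2}<\varepsilon\|u\|_{L^2}.\tag{4}$$

**Step 2: A long closed geodesic.** Since $u$ has compact support, (4) remains true when $K$ is the curvature along the orbit of any point close to $z$.

By Theorem E, $\gamma$ has transverse homoclinic orbits, and their union is dense in $H$. Pick one passing close to $z$. By shadowing, there is a closed geodesic $\gamma'$ which follows this orbit once and then stays near $\gamma$ for an arbitrarily long time. We can thus arrange that $d(\mu_{\gamma'},\mu_\gamma)<\varepsilon$ and that (4) holds for the curvature $K$ along $\gamma'$.

**Step 3: Entering a band.** The function $K$ is now periodic. By (4), the spectrum of the self-adjoint operator $-d^2/dx^2-K$ on $L^2(\mathbb R)$ meets $(-\varepsilon,\varepsilon)$. By Floquet theory [RS, XIII.16], this spectrum is the closure of the set of $s$ for which
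$$J''+(K+s)J=0$$
has monodromy with trace in $(-2,2)$. Choose such an $s$ with $|s|<\varepsilon$.

Cut $\gamma'$ at one point and at its finitely many self-intersections. Choose a smooth function $b$ along $\gamma'$ which vanishes near the cuts, satisfies $|b|\le|s|$, and equals $s$ outside a set of small measure. The monodromy depends continuously on the potential in $L^1$. So the monodromy for $K+b$ also has trace in $(-2,2)$.

Apply Lemma 3.1 to each arc between consecutive cuts. For small $\eta$, the supports are disjoint and each meets $\gamma'$ only along its own arc. We obtain a smooth metric, at $C^2$ distance $O(\varepsilon)$ from $g$, for which $\gamma'$ is an elliptic closed geodesic with the same measure $\mu_{\gamma'}$. Since $\varepsilon$ is arbitrary, $(g,\mu_\gamma)\in\mathcal Z^2$. ∎

## 6. Tangencies: Proof of Theorem B

In this section, metrics are smooth and the topology is $C^\infty$. We need three propositions.

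**Proposition 6.1.** *Suppose that a hyperbolic closed geodesic $\gamma$ of $g$ has a homoclinic tangency. If $\gamma'$ is equal or homoclinically related to $\gamma$, then $(g,\mu_{\gamma'})\in\mathcal Z^\infty$.*

Call an open set $\mathcal U\subset\mathcal G^\infty$ a *Newhouse domain* if some hyperbolic closed geodesic has a continuation $\gamma_g$ over $\mathcal U$ which has a homoclinic tangency for a dense set of $g\in\mathcal U$.

**Proposition 6.2.** *Every neighborhood of a metric with a homoclinic tangency contains a non-empty Newhouse domain.*

**Proposition 6.3.** *Every metric in $\mathcal E$ is a limit of metrics with a homoclinic tangency.*

For area-preserving maps, these mechanisms are known: see [Ne, Du] for elliptic points near tangencies, and [GT] for tangencies near elliptic points. Here they must be realized by perturbations of the metric, which are never local in $S$. Proposition 6.3 is proved in the Appendix.

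*Proof of Theorem B.* By Propositions 6.2 and 6.3, the union of the Newhouse domains contains a dense open subset of $\mathcal E$. So a generic $g\in\mathcal E$ lies in a Newhouse domain, is Kupka–Smale, and satisfies Theorem C.

By Theorem E, $\gamma_g$ has a transverse homoclinic orbit, and hence lies in a horseshoe $\Lambda$. Let $\gamma'$ be a closed orbit of $\Lambda$. Take $g_j\to g$ such that $\gamma_{g_j}$ has a homoclinic tangency. For large $j$, the continuation $\gamma'_j$ of $\gamma'$ is equal or homoclinically related to $\gamma_{g_j}$. Proposition 6.1 gives $(g_j,\mu_{\gamma'_j})\in\mathcal Z^\infty$, and therefore $(g,\mu_{\gamma'})\in\mathcal Z^\infty$.

By density of periodic measures, $(g,\nu^{\rm sym})\in\mathcal Z^\infty$ for every invariant probability $\nu$ on $\Lambda$. Theorem C completes the proof. ∎

*Proof of Proposition 6.1.* Let $c$ be the orbit of tangency, and let $J\neq0$ be a solution of (1) along $c$ decaying at both ends. Let $\Gamma$ be the union of $\gamma$, $\gamma'$, $c$ and, if $\gamma'\ne\gamma$, of two transverse heteroclinic orbits joining $\gamma$ to $\gamma'$ and back.

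Outside any neighborhood of $\gamma\cup\gamma'$, the projection of $\Gamma$ to $M$ has finite length, and its crossings with $c$ are transverse. So there is a small disc in $M$ which this projection crosses exactly once, along an arc of $c$.

Take a non-zero function $b\ge0$ supported in this arc. Let $g_s$ be the metric given by Lemma 3.1 for the function $sb$, with $\eta$ fixed so that the support lies in the disc. The orbits in $\Gamma$ are unchanged. Let $v^u$ and $v^s$ be the data of $J$ at the entrance and at the exit of the arc. For every $s$, they span the unstable and the stable direction at these respective points. By (2),
$$\omega(s):=\det\big(B(s)v^u,v^s\big)=s\int bJ^2\,dx+O(s^2).$$
Fix a small $\sigma>0$, so that $\omega(-\sigma)<0<\omega(\sigma)$.

For $g_\sigma$, the orbit $c$ is transverse, so $\Gamma$ is a hyperbolic set. By shadowing, $g_\sigma$ has closed geodesics $\gamma_n$ which follow $c$ and each heteroclinic orbit once, for a time of order $n$, and follow $\gamma'$ for a time of order $n^2$. The shadowing error tends to $0$. Thus $\mu_{\gamma_n}\to\mu_{\gamma'}$, and $\gamma_n$ crosses a slightly smaller disc exactly once, along an arc converging to that of $c$.

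Let $C_n$ be the transfer matrix along the rest of $\gamma_n$, from the exit back to the entrance. It expands the unstable direction and contracts the stable one, by factors tending to infinity and to zero. By continuity of the hyperbolic splitting, along a subsequence,
$$\frac{C_n}{\|C_n\|}\longrightarrow\big(v\mapsto a\det(v,v^s)\,v^u\big),\qquad a\ne0.$$

For $s\in[-\sigma,\sigma]$, apply Lemma 3.1 to $g_\sigma$ along the arc of $\gamma_n$, with the function $(s-\sigma)b$ and the same $\eta$. The geodesic $\gamma_n$ survives, and the transfer matrix $B_n(s)$ across its arc converges to $B(s)$. Therefore
$$\frac{{\rm tr}\big(C_nB_n(s)\big)}{\|C_n\|}\longrightarrow a\,\omega(s).$$
For large $n$, the trace changes sign on $[-\sigma,\sigma]$. At a zero of the trace, $\gamma_n$ is elliptic.

In every $C^k$ norm, the resulting metric is $O(\sigma)$-close to $g$, uniformly in $n$. Letting $n\to\infty$ and then $\sigma\to0$ gives the proposition. ∎

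For Proposition 6.2, we use the conservative version of Newhouse's theorem.

**Theorem F** (Duarte [Du]; see also [Go, Theorem 4]). *Let $(P_t)$ be a smooth family of area-preserving surface diffeomorphisms. Suppose that a saddle of $P_0$ has a quadratic homoclinic tangency which unfolds with non-zero speed. Then, arbitrarily close to $0$, there are open intervals in which the continuation of this saddle has a homoclinic tangency for a dense set of parameters.*

The construction takes place in an arbitrarily small neighborhood of the closure of the orbit of tangency. It therefore applies to Poincaré maps of geodesic flows, which preserve area in canonical coordinates over a fixed transversal curve.

*Proof of Proposition 6.2.* Let $c$ be a homoclinic tangency of $\gamma$. Choose an isolated arc of $c$ as above, on which $J$ does not vanish. Near this arc, $W^u(\gamma)$ and $W^s(\gamma)$ are the graphs of $dS^u$ and $dS^s$, where $|dS^u|_g=|dS^s|_g=1$.

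Let $F(y)$ be the restriction of $S^u-S^s$ to a transversal at the exit of the arc. Tangency means that $F'(0)=F''(0)=0$. It is quadratic if $F'''(0)\ne0$.

Replace $g$ by $e^{2t\varphi}g$, with $\varphi=b(x)y^m\chi(y/\eta)$ and $b\ge0$ non-zero. The function $S^s$ is unchanged at the exit. By the eikonal equation, the derivative of $S^u$ at $t=0$ is the integral of $\varphi$ along the geodesics of the unstable family. Hence
$$\partial_tF(y)\big|_{t=0}=y^m\int_0^\ell b(x)\Big(\frac{J(x)}{J(\ell)}\Big)^mdx+O(y^{m+1}),$$
and the integral is positive. With $m=3$, the tangency persists and can be made quadratic. With $m=1$, it then unfolds with non-zero speed.

Arbitrarily close to $g$, we thus find a metric $g_0$ with a quadratic tangency, together with a tensor $h$ such that $g_0+th$ unfolds it with non-zero speed. Let $X$ be a closed complement of $\mathbb Rh$ in the space of smooth symmetric tensors. Fix a small $\delta>0$. By the implicit function theorem, for every $k$ in a neighborhood $X_0$ of $0$ in $X$, the family
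$$g_0+k+th,\qquad |t|<\delta,$$
also unfolds a quadratic tangency of the continuation of $\gamma$ with non-zero speed.

Let $T\subset X_0\times(-\delta,\delta)$ be the closure of the set of pairs $(k,t)$ for which this continuation has a homoclinic tangency. By Theorem F, every slice $\{t:(k,t)\in T\}$ contains an interval. If $T$ were nowhere dense, its generic slice would be nowhere dense, by the Kuratowski–Ulam theorem. So the interior of $T$ is non-empty, and it defines a Newhouse domain. ∎

## 7. Appendix

### Hyperbolic classes: Proof of Lemma 5.2

We use the boundary periodic orbits of Newhouse and Palis [NP]. Let $H$ be a uniformly hyperbolic homoclinic class. It has a local product structure.

Suppose first that $H$ contains the strong unstable leaf of each of its points. Then the local stable manifolds of its points cover a neighborhood $U$ of $H$. The flow preserves a volume, so almost every point of $U$ is recurrent, and hence lies in $H$. Since $H$ is closed, it contains the interior of $U$. Thus $H$ is open and closed, $H=S$, and the flow is Anosov.

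Otherwise, some $z\in H$ is an endpoint of an open strong unstable arc disjoint from $H$. Call such an arc *free*. Its forward images are free arcs whose lengths tend to infinity.

Choose finitely many small product rectangles of $H$ in transversal discs, so that every forward orbit in $H$ meets them infinitely often. In each rectangle, the local stable curves are linearly ordered. A point with a long free arc lies on one of the two extreme curves. So the forward orbit of $z$ returns infinitely often to a single local stable curve.

A long return maps a slight enlargement of this curve into itself as a contraction. Its fixed point $p$ is periodic and lies in $H$. Moreover, $p$ is an endpoint of a free arc. If it were not, points of $H$ would accumulate on $p$ from both sides along its unstable curve. The local product structure would then give points of $H$ in the free arc of an iterate of $z$.

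Let $\gamma_p$ be the orbit of $p$. The flow images of the free arc at $p$ fill a component of $W^u(\gamma_p)\setminus\gamma_p$, which is thus disjoint from $H$. By Theorem E, this component contains a homoclinic orbit. That orbit is transverse, so it lies in the homoclinic class of $\gamma_p$, which is $H$. This contradiction excludes the second case. ∎

### Resonances: Proof of Proposition 6.3

As in Gelfreich and Turaev [GT], we use the fact that separatrices near a weak resonance split by less than any power of the parameter. We must also find a disc of polynomial size in $M$ in which to close the splitting.

Let $\gamma_0$ be an elliptic closed geodesic. Fix a short Fermi box $[0,\ell]\times[-\eta_0,\eta_0]$ which $\gamma_0$ crosses once, along its axis. Let $P$ be the Poincaré map on $\{x=0\}$.

**Step 1: Normal form.** Write the solutions of (1) along $\gamma_0$ as ${\rm Re}(z\zeta(x))$, where $z\in\mathbb C$ and $\zeta$ is a complex Floquet solution. The function $\zeta$ never vanishes.

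We use the perturbations of Klingenberg and Takens [KT]. For $m\ge2$, a conformal factor $e^{2\varphi}$ with $\varphi=b(x)y^m$ near the axis keeps $\gamma_0$ and the $(m-2)$-jet of $P$. To first order in $b$, it changes the $(m-1)$-jet by the flow of a non-zero multiple of the Hamiltonian
$$\int b(x)\,\big({\rm Re}\,z\zeta(x)\big)^m\,dx.$$
The coefficients of $|z|^2$ for $m=2$, of $|z|^4$ for $m=4$, and of $z^m$ are non-zero multiples of $\int b|\zeta|^2$, $\int b|\zeta|^4$ and $\int b\zeta^m$ respectively.

Using $m=2$, we make the rotation number equal to $p/q$, in lowest terms, with $q\ge5$. Using $m=4$ and then $m=q$, we make the twist coefficient and the first resonant coefficient non-zero. These perturbations are arbitrarily small. Using $m=2$ again, we embed the metric in a family for which $P_\tau$ has rotation number $p/q+\tau$.

Let $R$ be the rotation by $2\pi p/q$. By the resonant normal form theorem [AKN, Chapter 8], in suitable symplectic coordinates, $P_\tau$ agrees to any prescribed finite order in $(z,\tau)$ with the composition of $R$ and the time-one map of an $R$-invariant Hamiltonian
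$$H_\tau=Q_\tau(\rho)+\beta_\tau\,\rho^{q/2}\cos q\theta+O(\rho^{(q+1)/2}),\qquad
Q_\tau(\rho)=2\pi\tau\rho+\alpha_\tau\rho^2+O(\rho^3).$$
Here $(\rho,\theta)$ are symplectic polar coordinates and $\alpha_0\beta_0\ne0$.

**Step 2: A homoclinic orbit with a very small angle.** Take $\tau$ small with $\tau\alpha_0<0$. Then $Q_\tau$ has a critical point $\rho_\tau$ comparable to $|\tau|$. Put
$$\kappa=\rho_\tau^{q/4},\qquad \rho=\rho_\tau+\kappa w.$$
Since $q\ge5$, we have $\kappa/\rho_\tau\to0$. In the coordinates $(w,\theta)$, the time-one map of $H_\tau$ is the time-$\kappa$ map $\Phi^\kappa$ of a Hamiltonian converging smoothly on compact sets to the pendulum $\alpha_0w^2+\beta_0\cos q\theta$. This Hamiltonian has $q$ saddles, permuted transitively by $R$ and joined by separatrices.

Given $N$, choose the order of the normal form so that
$$P_\tau=R\circ\Phi^\kappa+O(\kappa^N)$$
in $C^3$ on compact sets of the $(w,\theta)$ cylinder. Below, the exponents $C_1,C_2$ are independent of $N$, and $\kappa$ is small in terms of $N$.

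For $|n|=O(1/\kappa)$, the iterate $P_\tau^n$ is $O(\kappa^{N-1})$-close in $C^2$ to $R^n\circ\Phi^{n\kappa}$. Apply the stable manifold theorem to the iterate $n=q\lfloor1/\kappa\rfloor$, whose saddles are uniformly hyperbolic. We find a hyperbolic orbit $O$ of period $q$ whose invariant curves follow compact parts of the separatrices within $O(\kappa^{N-1})$ in $C^1$.

These curves intersect in a fundamental domain in the middle of an upper separatrix. Otherwise, their arcs, joined by short transversal segments, would form a loop around the origin whose enclosed area changes under $P_\tau^q$.

Let $z_0$ be such an intersection, and put $z_n=P_\tau^n(z_0)$. Modulo $R$, this orbit advances along the separatrix by time steps close to $\kappa$. It then converges to $O$ at an exponential rate comparable to $\kappa$. Returning to the original coordinates costs only a fixed power of $\kappa$. So, for some $C_1$:

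- (a) the angle between the invariant curves at $z_0$ is at most $\kappa^{N-C_1}$;
- (b) the points of $O$ and the points $z_n$, $n\ne0$, lie at distance at least $\kappa^{C_1}$ from $z_0$;
- (c) for $|n|\ge\kappa^{-2}$, the distance from $z_n$ to $O$ is $O(\kappa^\infty)$.

**Step 3: An isolated arc.** In the Fermi box, the geodesic issued from a point $z$ of the section is a graph $y_z(x)$. The difference $y_z-y_{z_0}$ solves a linear second order equation with bounded coefficients. So $|y_z-y_{z_0}|+|y_z'-y_{z_0}'|$ is comparable to $|z-z_0|$ throughout $[0,\ell]$, and
$${\rm Leb}\{x\in[0,\ell]:|y_z(x)-y_{z_0}(x)|<10\eta\}=O\big(\eta/|z-z_0|\big).$$

Take $\eta=\kappa^{C_2}$ with $C_2=C_1+3$. Sum this estimate over $z\in O$ and over $z=z_n$ with $0<|n|<\kappa^{-2}$. By (b), the total measure is $O(\kappa)$. By (c), the remaining strands lie within $\eta$ of those of $O$.

Normalize $J^u$ and $J^s$ along the homoclinic geodesic so that their data at $z_0$ are unit vectors. By (a), we can choose the signs so that these vectors are close. On at least half of the arc, $|J^u|$ is bounded below by a fixed positive constant. We therefore find a disc of radius $2\eta$ such that:

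- it misses the closed geodesic of $O$;
- the homoclinic geodesic crosses it exactly once, through its center;
- on this crossing, $J^uJ^s$ is bounded below by a fixed positive constant.

**Step 4: Closing the angle.** Apply Lemma 3.1 inside this disc to $sb$, where $b\ge0$ is a standard bump of height $1$ and width $\eta$. The closed geodesic of $O$ and its homoclinic orbit are preserved.

In (2), take $J_1=J^u$ and $J_2=J^s$. The first term on the right is $O(\kappa^{N-C_1})$, by (a). For $|s|\le1$, the integral is bounded below by a constant times $\eta$. So the determinant vanishes for some $s=O(\kappa^{N-C_1-C_2})$, and the homoclinic orbit is then a tangency.

The $C^k$ norm of this perturbation is
$$O(|s|\,\eta^{-k})=O\big(\kappa^{N-C_1-(k+1)C_2}\big).$$
Given $k$, we choose $N$ so that the exponent is positive, and then let $\tau\to0$. ∎

### Facts on hyperbolic sets

We refer to [FH] for the following standard facts. Two hyperbolic closed orbits are *homoclinically related* if the unstable manifold of each meets the stable manifold of the other transversally. This relation persists under perturbation. The *homoclinic class* of $\gamma$ is the closure of the union of $\gamma$ and the closed orbits related to it.

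If $\gamma$ has a transverse homoclinic orbit, such orbits are dense in its class. In that case $\gamma$ lies in a *horseshoe*, that is, a locally maximal hyperbolic set which is the suspension of a transitive subshift of finite type with positive entropy. A uniformly hyperbolic homoclinic class has a local product structure, and all its closed orbits are homoclinically related.

Finally, we used Selgrade's criterion [Se]: a linear cocycle over a chain recurrent flow on a compact space is uniformly hyperbolic if it has no non-zero bounded orbit.

## References

[An] N. Anantharaman, *Entropy and the localization of eigenfunctions*, Ann. of Math. 168 (2008).

[Ano] D. V. Anosov, *On generic properties of closed geodesics*, Math. USSR Izv. 21 (1983).

[Ar] V. I. Arnold, *Modes and quasimodes*, Funct. Anal. Appl. 6 (1972).

[AKN] V. I. Arnold, V. V. Kozlov, A. I. Neishtadt, *Mathematical Aspects of Classical and Celestial Mechanics*, 3rd ed., Springer, 2006.

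[BL] V. M. Babich, V. F. Lazutkin, *Eigenfunctions concentrated near a closed geodesic*, Topics in Math. Phys. 2 (1968).

[Br] S. Brooks, *Logarithmic-scale quasimodes that do not equidistribute*, arXiv:1303.2484.

[CdV] Y. Colin de Verdière, *Modes and quasi-modes on surfaces: variation on an idea of Andrew Hassell*, arXiv:0902.2095.

[CdVP] Y. Colin de Verdière, B. Parisse, *Équilibre instable en régime semi-classique I*, Comm. Partial Differential Equations 19 (1994).

[CM] G. Contreras, M. Mazzucchelli, *Proof of the $C^2$-stability conjecture for geodesic flows of closed surfaces*, Duke Math. J. 173 (2024).

[CO] G. Contreras, F. Oliveira, *Homoclinic orbits for geodesic flows of surfaces*, arXiv:2205.14848.

[CP] G. Contreras, G. Paternain, *Genericity of geodesic flows with positive topological entropy on $S^2$*, J. Differential Geom. 61 (2002).

[Du] P. Duarte, *Elliptic isles in families of area-preserving maps*, Ergodic Theory Dynam. Systems 28 (2008).

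[EN] S. Eswarathasan, S. Nonnenmacher, *Strong scarring of logarithmic quasimodes*, Ann. Inst. Fourier 67 (2017).

[FH] T. Fisher, B. Hasselblatt, *Hyperbolic Flows*, EMS, 2019.

[GT] V. Gelfreich, D. Turaev, *Universal dynamics in a neighborhood of a generic elliptic periodic point*, Regul. Chaotic Dyn. 15 (2010).

[Go] A. Gorodetski, *On stochastic sea of the standard map*, Comm. Math. Phys. 309 (2012).

[Ha] A. Hassell, *Ergodic billiards that are not quantum unique ergodic*, Ann. of Math. 171 (2010).

[JZ] D. Jakobson, S. Zelditch, *Classical limits of eigenfunctions for some completely integrable systems*, in Emerging Applications of Number Theory, Springer, 1999.

[Jo] R. Johnson, *Exponential dichotomy, rotation number, and linear differential operators with bounded coefficients*, J. Differential Equations 61 (1986).

[Kl] W. Klingenberg, *Riemannian manifolds with geodesic flow of Anosov type*, Ann. of Math. 99 (1974).

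[KT] W. Klingenberg, F. Takens, *Generic properties of geodesic flows*, Math. Ann. 197 (1972).

[Ne] S. Newhouse, *Quasi-elliptic periodic points in conservative dynamical systems*, Amer. J. Math. 99 (1977).

[NP] S. Newhouse, J. Palis, *Hyperbolic nonwandering sets on two-dimensional manifolds*, in Dynamical Systems, Academic Press, 1973.

[No] S. Nonnenmacher, *Some open questions in "wave chaos"*, Nonlinearity 21 (2008).

[Ra] J. Ralston, *Approximate eigenfunctions of the Laplacian*, J. Differential Geom. 12 (1977).

[RS] M. Reed, B. Simon, *Methods of Modern Mathematical Physics IV*, Academic Press, 1978.

[Se] J. Selgrade, *Isolated invariant sets for flows on vector bundles*, Trans. Amer. Math. Soc. 203 (1975).

[Si] K. Sigmund, *On the space of invariant measures for hyperbolic flows*, Amer. J. Math. 94 (1972).

[Ze] S. Zelditch, *Recent developments in mathematical quantum chaos*, arXiv:0911.4312.

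[Zw] M. Zworski, *Semiclassical Analysis*, AMS, 2012.
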